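\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\ev}{ev}

\title[Lagrangian fillings and Legendrian doubles]
{Lagrangian fillings and the classification of Legendrian doubles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two copies of an $n$-dimensional exact Lagrangian filling $L$ glue to a closed Legendrian $\Lambda(L,L)$ in contact $(2n+1)$-space. We prove that its Legendrian isotopy class depends only on the product $L\times[0,1]$ with the trivialization of its complexified tangent bundle. These data form a complete invariant when $n=2$, and when $n\geq5$ and $L$ is spin. The spin condition cannot be removed: for $n\geq8$ we construct fillings with different integral homology and isotopic doubles. This yields exact Lagrangian cobordisms that are not homology cobordisms, contrary to a conjecture of Biran and Cornea.
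\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a connected exact Lagrangian filling, of dimension $n\geq2$, of a closed Legendrian $\Sigma$ in standard contact $\R^{2n-1}$. A construction of Ekholm \cite{E} joins two copies of $L$ along $\Sigma$ and produces a closed Legendrian $\Lambda(L,L)\subset\R^{2n+1}$, the \emph{double} of $L$. Courte and Ekholm \cite{CE} proved that, up to Legendrian isotopy, the double depends only on the manifold $L$ and on the trivialization $\tau$ of $TL\otimes\C$ that comes from the embedding. Hughes and Roy \cite{HR} identified the doubles of weave fillings with connected sums of standard tori. Yildirim \cite{Y} extended the theorem of Courte and Ekholm to fillings in the pages of any open book, and showed that doubles bound flexible Lagrangians in the sense of \cite{EGL}. We ask here when two \emph{different} pairs $(L,\tau)$ have the same double.

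The answer involves the product $N=L\times[0,1]$, with its corners rounded. We also write $\tau$ for the resulting trivialization of $TN\otimes\C$, and we use primes for a second filling of the same dimension. Spin manifolds are understood to be orientable.

\begin{thm}\label{t:main}
Let $L$ and $L'$ be connected exact fillings of dimension $n\geq2$.
\begin{enumerate}
\item[(a)] If some diffeomorphism $N\to N'$ carries $\tau$ to $\tau'$, then $\Lambda(L,L)$ and $\Lambda(L',L')$ are Legendrian isotopic.
\item[(b)] The converse holds if $n=2$. It also holds if $n\geq5$ and $L$ is spin.
\end{enumerate}
\end{thm}

For $n=3,4$ and $L$ spin we obtain a weaker converse: $N'$ is an s-cobordism from $L$ to itself, so that $L$ and $L'$ are simple homotopy equivalent. We do not know whether $N$ and $N'$ must then be diffeomorphic.

\begin{cor}\label{c:unknot}
For every $n\geq2$, the double $\Lambda(L,L)$ is the Legendrian unknot if and only if it is diffeomorphic to $S^n$. For $n\neq4$ this happens exactly when $L$ is contractible.
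\end{cor}

\begin{cor}\label{c:surf}
Doubles of connected surfaces, orientable or not, are classified up to Legendrian isotopy by their Euler characteristic and Maslov number.
\end{cor}

One might expect the spin hypothesis to be an artifact of orienting moduli spaces. In fact the converse is false without it.

\begin{thm}\label{t:nonspin}
For every $n\geq8$ there are simply connected, non-spin exact fillings $L$ and $L'$ of dimension $n$ such that $\Lambda(L,L)$ and $\Lambda(L',L')$ are Legendrian isotopic and $H_3(L;\Z)\cong H_3(L';\Z)\oplus\Z/3$.
\end{thm}

We do not find a complete invariant for non-spin doubles. Theorem \ref{t:nonspin} and \cite{Y} show that a Legendrian need not determine the homology of its flexible fillings. This answers \cite[Problem 4.13]{EGL} negatively in general; Lazarev \cite[Theorem 1.16]{La} gave a positive answer for cohomology under hypotheses that include spin. Biran and Cornea conjectured that every exact Lagrangian cobordism is Hamiltonian isotopic to a Lagrangian suspension, see \cite[Section 1]{Su}. This fails as well.

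\begin{cor}\label{c:BC}
For every $n\geq8$ there are a closed exact Lagrangian $Q$ in a Liouville manifold of dimension $2n$ and an exact Lagrangian cobordism $W^+$ from $Q$ to itself with $H_*(W^+,Q;\Z)\neq0$. In particular, $W^+$ is not Hamiltonian isotopic to a suspension.
\end{cor}

Theorem \ref{t:main}(a) is in the spirit of the uniqueness theorem for flexible Lagrangians \cite{EGL}, but our proof uses only general position and the h-principle for Legendrians with boundary, as in \cite{CE}. Part (b) rests on a theorem of Su\'arez \cite{Su}. We verify its hypotheses by filling with holomorphic disks, following the pattern of \cite{McD,BGZ}. For cobordisms between closed Lagrangians, the statements on mod $2$ homology and on $\pi_1$-surjectivity in Proposition \ref{p:fill} go back to \cite{BC} and \cite{BS}. The examples of Theorem \ref{t:nonspin} are a parametrized form of Lambert-Cole's Legendrian products \cite{LC}. Related flexibility phenomena, involving Moore spaces and twisted coefficients, appear in \cite{LS} and \cite{MS}.

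\section{Doubles and collapses}

\subsection{Notation for trivializations and Liouville manifolds}

Contact structures are cooriented, and contact embeddings respect coorientations. A $1$-jet space carries the form $dz-p\,dq$, and $j^1g$ is the Legendrian graph of a function $g$. We regard $\R^{2n+1}$ as an open subset of the standard sphere, which does not affect Legendrian isotopy classes. We use the neighborhood theorems and the h-principles for isotropic submanifolds of \cite[Chapters 6 and 7]{CiE}.

Trivializations are taken up to homotopy. For dimension reasons we need not distinguish them from stable trivializations. A Legendrian immersion in $\R^{2n+1}$ induces a trivialization of the complexified tangent bundle of its source.

A \emph{defining function} on a compact manifold $L$ is a function $\phi\geq0$ whose zero set is $\del L$ and is regular. We use the model
\[N=\{(q,w)\in L\times\R : w^2\leq\phi(q)\}.\]
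Its boundary $DL$ has halves $L_\pm=DL\cap\{\pm w\geq0\}$ and a fold map $\pi\colon DL\to L$.

Let $(V,\beta)$ be the completion of a Liouville domain, with Liouville field $Z$ and skeleton $K$. The ideal contact boundary $\del_\infty V$ is the space of trajectories of $Z$ in $V\setminus K$, and $V\setminus K$ is its symplectization. We give $V\times\C$ the form $\lambda=\beta+\frac12(x\,dy-y\,dx)$ and put $Y(V,\beta)=\del_\infty(V\times\C)$. A properly embedded Lagrangian $\hat L\subset V$ is \emph{conical} if $\beta|_{\hat L}=0$. We then write $L$ for its intersection with a large Liouville subdomain.

\subsection{The double}

Let $\hat L$ be an exact filling in the symplectization of $\R^{2n-1}$, which we view inside $\C^n$. The radial Liouville form $\beta_0$ restricts to $dh$ on $\hat L$, with $h$ compactly supported. Extend $h$ with compact support to $\C^n$. Then $\hat L$ is conical for $\beta=\beta_0-dh$.

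Away from the binding $\{x=y=0\}$, the manifold $Y(\C^n,\beta)$ is $\C^n\times S^1$ with the form $\beta+\frac12d\theta$. The map $(m,\theta)\mapsto(m,\theta-2h(m))$ extends to a contactomorphism onto $Y(\C^n,\beta_0)=S^{2n+1}$. The image of $\del_\infty(\hat L\times\R)$ consists of the Legendrian lifts of two copies of $\hat L$ in opposite pages, joined along $\Sigma$ in the binding. This is the shape given to Ekholm's double in \cite[Section 3.1]{CE}, and it is the description used in \cite{Y}. We accordingly set
\[\Lambda(L,L)=\del_\infty(\hat L\times\R)\subset Y(\C^n,\beta)\cong S^{2n+1}.\]
This Legendrian bounds a copy of $N$ in $\hat L\times\R$. The contact structure is stably the tangent bundle of $\C^n\times\C$, and hence
\begin{equation}\label{e:triv}
\text{the trivialization induced on $\Lambda(L,L)=\del N$ is the restriction of $\tau$.}
\end{equation}

\subsection{Collapses}

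Let $\Lambda$ be a Legendrian in a contact manifold $(M,\ker\alpha)$, and let $e\colon L\to M$ be a Legendrian embedding of a compact connected manifold with non-empty boundary. A \emph{collapse} of $\Lambda$ onto $e$ is a smooth family of maps $e_t\colon DL\to M$, $t\in[0,1]$, such that:
\begin{enumerate}
\item $e_t$ is a Legendrian embedding for $t>0$, and $e_1(DL)=\Lambda$;
\item $e_0=e\circ\pi$;
\item $\alpha(\del_te_t)|_{t=0}=a(q)w^3$ for a function $a$ on $L$ without zeros.
\end{enumerate}
The notion does not depend on $\alpha$ or $\phi$. It is preserved by contact embeddings defined near the \emph{trace} $\bigcup_te_t(DL)$. When $M=\R^{2n+1}$, the regular homotopy $e_t|_{\operatorname{int}L_+}$ shows that $e$ induces the same trivialization on $L$ as $\Lambda$ does on $L_+$.

\begin{lem}\label{l:collapse}
If $\Lambda\subset\R^{2n+1}$ collapses onto $e$, then the Legendrian isotopy class of $\Lambda$ is determined by $L$ and the trivialization induced by $e$.
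\end{lem}

\begin{proof}
Extend $e$ over a collar and choose a standard $1$-jet neighborhood of it. For small $t$ write $e_t=(q_t,p_t,z_t)$, so that $p_0=0$ and $z_0=0$. The maps $(q_t,p_t/t,z_t/t)$ are Legendrian and extend smoothly to $t=0$. The last coordinate of the limit is $aw^3$, where $a$ has no zeros. The Legendrian condition then forces the limit to be
\[(q,w)\longmapsto\bigl(q,\;w(\phi\,da+\tfrac32a\,d\phi),\;aw^3\bigr).\]
This is an embedding, with front $z=\pm a\phi^{3/2}$. Deform $|a|$ to $1$, and shrink the fibers so that these isotopies stay in the chosen neighborhood. We find that $\Lambda$ is isotopic to the Legendrian with front $z=\pm\eps\phi^{3/2}$, for small $\eps$, in any standard neighborhood of $e$. By isotopy extension, the class of $\Lambda$ depends only on the Legendrian isotopy class of $e$.

That class is determined by the trivialization, as observed in \cite{CE}. Indeed, the h-principle joins two embeddings with the same trivialization by a Legendrian regular homotopy. Generically this homotopy embeds an $(n-1)$-dimensional spine of $L$ at all times, and $L$ can be isotoped into any neighborhood of the spine.
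\end{proof}

\subsection{A chart containing the double}

\begin{lem}\label{l:chart}
Let $\hat L\subset(V,\beta)$ be conical, let $Y=Y(V,\beta)$, and let $K^-\subset Y$ be the set of trajectories in $K\times i\R_{<0}$. There is a contactomorphism
\[j\colon Y\setminus K^-\longrightarrow(V\times\R,\ \beta+dz)\]
such that the image of $\Lambda=\del_\infty(\hat L\times\R)$ collapses onto $L\times\{0\}$.
\end{lem}

\begin{proof}
Let $s\in[-3,\infty)$ be a coordinate on the end of $V$ with $Z=\del_s$. Take a non-decreasing function $\psi(s)$ that vanishes for $s\leq-2$ and equals $e^s$ for $s\geq-1$. Then $\phi=1-\psi$ extends by $1$ to a proper function on $V$ with $\phi>2Z\phi$. It is a defining function on $L=\hat L\cap\{\phi\geq0\}$.

Consider the hypersurface $P=\{y=\phi(m)-x^2\}\subset V\times\C$. On $P$, the derivative of $y+x^2-\phi$ along the Liouville field is $\frac12(\phi+x^2)-Z\phi>0$. So a trajectory meets $P$ at most once. The function $y+x^2-\phi$ tends to $-1$ in backward time. It tends to $+\infty$ in forward time, except on $K\times i\R_{\leq0}$, where it stays negative. Thus $P$ is identified with $Y\setminus K^-$.

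In the coordinates $(m,x)$ the contact form on $P$ is
\[\alpha=\beta-(\phi-x^2)\,dx+\tfrac12d\bigl(x(\phi-x^2)\bigr).\]
Define a vector field $H$ on $V$ by $\iota_Hd\beta=-d\phi$. Its flow $H^u$ is complete, since $\phi$ is proper, and $\beta(H)=Z\phi$. The kernel of $d\alpha$ is spanned by $\del_x+H$, and
\[\alpha(\del_x+H)=k-\tfrac12x^2,\qquad\text{where } k=Z\phi-\tfrac12\phi<0.\]
Hence every Reeb trajectory is complete and crosses $\{x=0\}$ exactly once. On that slice $\alpha=\beta$. The Reeb flow therefore gives a strict contactomorphism $P\to V\times\R$,
\[j(m,x)=\Bigl(H^{-x}(m),\ \int_0^x\bigl(k(H^{u-x}(m))-\tfrac12u^2\bigr)du\Bigr).\]

In $P$ we have $\Lambda=\{m\in L,\ x^2=\phi(m)\}$. Repeat the construction with $\eps^2\phi$ in place of $\phi$, for $0<\eps\leq1$, and put $x=\eps w$ and $t=\eps^3$. The image of $\Lambda$ is then parametrized by
\[e_t(m,w)=\Bigl(H^{-tw}(m),\ t\int_0^w\bigl(k(H^{t(u-w)}(m))-\tfrac12u^2\bigr)du\Bigr).\]
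This family is smooth up to $t=0$, where it is the fold onto $L\times\{0\}$. At $t=0$ we have
\[(\beta+dz)(\del_te_t)=-wZ\phi+wk-\tfrac16w^3=-\tfrac23w^3.\qedhere\]
\end{proof}

Taking $V=\C^n$ and using \eqref{e:triv} and Lemma \ref{l:collapse}, we obtain a way to recognize doubles.

\begin{cor}\label{c:recog}
Let $L$ be a filling with trivialization $\tau$. A Legendrian in $\R^{2n+1}$ that collapses onto an embedding of $L$ inducing $\tau$ is Legendrian isotopic to $\Lambda(L,L)$.
\end{cor}

\section{Proofs of Theorem \ref{t:main} and Corollaries \ref{c:unknot} and \ref{c:surf}}

\subsection{Proof of Theorem \ref{t:main}(a)}

\subsubsection*{Step 1: A contact manifold associated with $N$}
Choose a metric on $N$, a defining function $f$, and a vector field $X$ that points outward along $\del N$. The form $\beta_X=d\langle p,X\rangle-p\,dq$ on $T^*N$ vanishes on the zero section. Its Liouville field is the sum of $p\,\del_p$ and the cotangent lift of $X$.

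Put $Y=\{|p|^2=f\}$. For small $\eps>0$, the derivative of $|p|^2-f$ along the Liouville field of $\beta_{\eps X}$ is at least $f-\eps Xf$ on $Y$, which is positive. So $Y$ is a contact manifold containing the Legendrian $\Lambda=\del N$. The choices form a convex set, and Moser's vector field is tangent to a submanifold that remains Legendrian. By Gray stability, $(Y,\Lambda)$ depends only on $N$. The trivialization $\tau$ stably trivializes the contact structure of $Y$, and this restricts to $\tau$ on $\Lambda$.

\subsubsection*{Step 2: The chart given by a product structure}
Choose a Morse defining function $\phi$ on $L$ with no interior local minimum. Put $X_L=-c\nabla\phi$ with $c>0$ small, and let $V$ be the completion of the Liouville domain $(\{|p|^2\leq\phi\},\beta_{X_L})$ in $T^*L$. Its skeleton $K$ is the union of the stable manifolds of $X_L$, which have dimension at most $n-1$.

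On $N=\{x^2\leq\phi\}$ take $f=\phi-x^2$ and $X=X_L+\frac12x\del_x$. Then $\beta_X$ is the form $\lambda$ on $V\times\C$. For all $\eps\in(0,1]$, the derivative of $|p|^2+y^2+x^2-\phi$ along the Liouville field of $\beta_{\eps X}$ is at least $|p|^2+y^2+\eps x^2+\eps c|\nabla\phi|^2$. This is positive on $Y$. Hence $(Y,\Lambda)$ is the pair of Lemma \ref{l:chart}, and we get a chart $j\colon Y\setminus K^-\to V\times\R$.

\subsubsection*{Step 3: Two collapses in one chart}
Identify $(N',\tau')$ with $(N,\tau)$. Step 2 for $L'$ gives a second chart of the same $Y$, and hence a collapse of $\Lambda$ onto a copy of $L'$ in $Y$. Its trace is the image of a manifold of dimension $n+1$. The compact set $K^-$ is disjoint from $\Lambda$ and is a finite union of submanifolds of dimension at most $n-1$, whereas $\dim Y=2n+1$.

Contact vector fields supported away from $\Lambda$ span $TY$ along $K^-$. By parametric transversality, a contact isotopy fixing $\Lambda$ moves the trace off $K^-$. Thus, in $V\times\R$, the Legendrian $j(\Lambda)$ collapses both onto $L\times\{0\}$ and onto a copy of $L'$.

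\subsubsection*{Step 4: Embedding the chart}
Let $O\subset V\times\R$ be the product of the interior of a large Liouville subdomain with a large interval, so that $O$ contains both traces. The contact flow $(m,z)\mapsto(Z^{-t}(m),e^{-t}z)$ moves $O$ into a standard neighborhood of $L\times\{0\}$. Composing with a standard neighborhood of a Legendrian copy of $L$ in $\R^{2n+1}$, we get a contact embedding $i\colon O\to\R^{2n+1}$ that induces $\tau$ on $L\times\{0\}$.

The contact structure of $O$ now has two stable trivializations, one from $i$ and one from Step 1. Both restrict to $\tau$ on the half $L_+\subset\Lambda$, whose inclusion into $O$ is a homotopy equivalence. So they agree on $O$. In particular, $i$ induces $\tau'$ on the half $L'_+\subset\Lambda$. By Corollary \ref{c:recog}, $i(j(\Lambda))$ is isotopic to both $\Lambda(L,L)$ and $\Lambda(L',L')$.\qed

\subsection{Fillings of a double}\label{s:fill}

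We regard the compact part of a filling of $\Lambda(L,L)$ as a cobordism from $L_-$ to $L_+$ with vertical boundary $\Sigma\times[0,1]$.

\begin{prop}\label{p:fill}
Let $W$ be any exact filling of $\Lambda=\Lambda(L,L)$ in the symplectization of $S^{2n+1}$.
\begin{enumerate}
\item[(i)] The map $\pi_1\Lambda\to\pi_1W$ is the fold $\pi_1\Lambda\to\pi_1L$ followed by a surjection $\pi_1L\to\pi_1W$.
\item[(ii)] $H_*(W,L_\pm;\Z/2)=0$.
\item[(iii)] If $L$ is spin and the surjection in (i) is injective, then the inclusions $L_\pm\to W$ are simple homotopy equivalences.
\end{enumerate}
\end{prop}

\subsubsection*{Step 1: A family of holomorphic disks}
We view $W$ in $(\C^n\times\C,\lambda)$. It has no closed components, by Gromov's theorem, so it is connected. Choose a closed ball $B\subset\C^n$ and a closed disk $D\subset\C$, centered at $0$, such that $W=\hat L\times\R$ outside $B\times D$. We also ask that $\beta=\beta_0$ outside $B$, so that $\hat L$ is a cone there. Let $\gamma$ be a smooth convex closed curve in the upper half-plane that contains a neighborhood of $D\cap\R$ in $\R$. It bounds a region $\Omega$ of area $A$. Fix $b\in\gamma\setminus D$ and put
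\[T=\bigl(W\cap(\C^n\times D)\bigr)\cup\bigl(\hat L\times(\gamma\setminus D)\bigr).\]
Cutting the Lagrangian $T$ along $\hat L\times\{b\}$ gives back a copy of $W$. Since $W$ is exact, the period of $\lambda$ on a loop in $T$ is $A$ times its intersection number with $\hat L\times\{b\}$.

Let $J$ be a compatible almost complex structure that is standard outside $B\times D$. Let $\M$ be the space of unparametrized $J$-holomorphic disks $u=(u_1,u_2)$ with boundary on $T$, area $A$ and Maslov index $2$. It contains the \emph{standard} disks $\{m\}\times\Omega$ for $m\in\hat L\setminus\operatorname{int}B$, and these are regular. We note three properties of a disk $u\in\M$.

First, $u_2$ is holomorphic where its value lies outside $D$. By the open mapping theorem its image lies in $\Omega\cup D$. At a boundary point with $u_2=b$, the map $u_2$ is not locally constant, since otherwise $u_2\equiv b$ and $u$ has area zero. It takes values on one side of $\gamma$, so by reflection the boundary of $u$ crosses $\hat L\times\{b\}$ transversely and positively. Since the area is $A$, there is exactly one such point. Let $\ev(u)\in\hat L$ be the value of $u_1$ there.

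Second, where $u_1\notin B$ the function $|u_1|^2$ is subharmonic and satisfies the Neumann boundary condition. By the maximum principle and Hopf's lemma, either $u_1$ takes values in $B$, or $u_1$ is constant and $u$ is standard.

Third, $A$ is the least positive area of a disk on $T$. So there is no bubbling, and $u$ is simple by \cite{Lz}. If $u$ avoids the interior of $B\times D$, then $u_1$ is a holomorphic disk on the exact Lagrangian $\hat L$, and $u$ is again standard. Every other disk has injective points where $J$ may be perturbed.

It follows that for generic $J$ the space $\M$ is an $n$-manifold, and that $\ev\colon\M\to\hat L$ is proper and is a diffeomorphism over $\hat L\setminus B$. Take $L=\hat L\cap B'$ for a ball $B'$ larger than $B$, and replace $\M$ by $\ev^{-1}(L)$. Cutting the boundary of each disk at its crossing point gives a map
\[\Psi\colon\M\times[0,1]\longrightarrow W\]
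to the compact part of $W$. On the two ends, $\Psi$ equals $\ev$, as a map to $L_-$ and to $L_+$ respectively. Over a neighborhood of $\Sigma\times[0,1]$ it is a diffeomorphism, and we may take it to be the identity on $\Sigma\times[0,1]$.

\subsubsection*{Step 2: Proof of (i) and (ii)}
A component of $\M$ with non-empty boundary has mod $2$ degree one over $L$. As $\ev$ is a diffeomorphism over a collar of $\Sigma$, there is exactly one such component. We discard the others. Now $\ev$ and $\Psi$ are maps of connected manifolds, each a diffeomorphism over an open set. Both are surjective on $\pi_1$. Otherwise one of them would lift to a non-trivial connected cover, and the lift would have mod $2$ degree one on one sheet and zero on another.

The surjectivity of $\Psi_*$ shows that $\pi_1L_\pm\to\pi_1W$ is onto. That of $\ev_*$ shows that every path in $L$ with ends on $\Sigma$ lifts, up to homotopy, to $\M$. Then $\Psi$ is a homotopy in $W$ between the copies of this path in $L_-$ and $L_+$, with ends moving along $\Sigma\times[0,1]$. Every loop in $\Lambda$ is a concatenation of such paths, which proves (i).

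Since $\Psi$ has mod $2$ degree one, Poincar\'e--Lefschetz duality shows that
\[0=H_*(\M\times[0,1],\M\times\{0\};\Z/2)\longrightarrow H_*(W,L_-;\Z/2)\]
is surjective. The same holds at the other end, which proves (ii).

\subsubsection*{Step 3: Closing up, and proof of (iii)}
Attach the generalized Weinstein handle $T^*L$ to $(B',\beta)$ along $\Sigma$, and complete. The resulting Liouville manifold $V^+$ contains the closed Lagrangian $Q=L\cup_\Sigma L$, on which the Liouville form vanishes. Adding the product of $\R$ and the core of the handle to $W\cap(B'\times\C)$ gives an exact Lagrangian cobordism $W^+\subset V^+\times\C$ from $Q$ to $Q$. At each end, $(W^+,Q)$ and $(W,L_\pm)$ have the same relative cells. This construction does not use the hypotheses of (iii).

Now assume these hypotheses. Then $Q$ is spin, and so is $W^+$, because $H^*(W^+,Q;\Z/2)=0$. By van Kampen's theorem, both ends of $W^+$ induce isomorphisms on $\pi_1$. We use the Main Theorem of \cite{Su}: \emph{an exact, orientable and spin Lagrangian cobordism of dimension greater than $5$, between closed Lagrangians in a tame symplectic manifold, is diffeomorphic to the product cobordism if both ends induce isomorphisms on $\pi_1$.}

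To cover all $n$, apply this to the products of $W^+$ with the zero sections of $T^*S^4$ and $T^*\mathbb{HP}^2$. It follows that $Q\to W^+$ is a homotopy equivalence. By the product formula \cite[\S23]{Co}, its Whitehead torsion is killed by $\chi(S^4)=2$ and by $\chi(\mathbb{HP}^2)=3$, so it vanishes.

The chain complex of $(W,L_\pm)$ over $\Z[\pi_1L]$ is obtained from that of $(W^+,Q)$ by changing rings along the fold $\pi_1Q\to\pi_1L$. It is therefore acyclic with zero torsion. This proves (iii).\qed

\subsection{Proof of Theorem \ref{t:main}(b)}\label{s:conv}

A translation in the $y$-direction, cut off far away, moves $\hat L'\times\R$ off the skeleton of $\C^n\times\C$ by a compactly supported Hamiltonian isotopy. So $\Lambda(L',L')$ has an exact filling in the symplectization that is diffeomorphic to $N'$, and likewise for $L$. If the two doubles are Legendrian isotopic, we may therefore regard $N$ and $N'$ as fillings of one Legendrian $\Lambda$. By \eqref{e:triv}, $\tau$ and $\tau'$ agree on $\Lambda$.

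Proposition \ref{p:fill}(i), applied to $N'$ as a filling of $\Lambda(L,L)$, gives
\[\ker(\pi_1\Lambda\to\pi_1N)\subset\ker(\pi_1\Lambda\to\pi_1N').\]
Exchanging the roles of $L$ and $L'$ gives equality. Hence $\pi_1L\to\pi_1N'$ is injective. If $L$ is spin, part (iii) shows that $N'$ is an s-cobordism from $L_-$ to $L_+$, in every dimension. For $n\geq5$ the s-cobordism theorem gives a diffeomorphism $N\to N'$ that is the identity on $L_-$. It carries $\tau$ to $\tau'$, since they agree on the deformation retract $L_-$.

For $n=2$, the manifold $N$ is a handlebody of genus $1-\chi(L)$. The trivialization $\tau$ is determined by its Maslov class $\mu\in H^1(N;\Z)$, which reduces to $w_1(N)$. By handle slides and the Euclidean algorithm, we can arrange that $\mu$ vanishes on all handles but one, where it equals its divisibility. So $(N,\tau)$ is determined by $\chi(L)$ and this divisibility. Both are invariants of $\Lambda$, because $\chi(\Lambda)=2\chi(L)$ and $\pi_1\Lambda\to\pi_1N$ is onto.\qed

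\subsection{Proofs of Corollaries \ref{c:unknot} and \ref{c:surf}}

Corollary \ref{c:surf} follows from the last paragraph and Theorem \ref{t:main}(a).

If $DL\cong S^n$, then $L$ is a retract of $S^n$ with $H_n(L)=0$, so it is contractible. Suppose now that $L$ is contractible. We claim that $N$ is a disk, provided that $DL\cong S^4$ when $n=4$. For $n=2$ this is clear, and for $n=3$ it follows from the Poincar\'e conjecture. For $n\geq4$ it is \cite[\S9, Propositions A and C]{Mi}, since $DL$ is simply connected. A disk has only one trivialization. By Theorem \ref{t:main}(a), $\Lambda(L,L)$ is isotopic to the double of a flat disk, which is the unknot.\qed

\section{Non-spin doubles}

The doubles in Theorem \ref{t:nonspin} will be the two resolutions of an immersed Legendrian with a circle of double points. In one front projection, the resolutions differ by a cobordism with homology $\Z/3$. In another, which exists only because the Legendrian is not spin, they differ by an h-cobordism. Throughout, $n\geq8$.

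\subsection{Two critical circles}

For $\sigma\in\{0,1\}$ define a function on $S^1\times\C\times\C\times\R^{n-5}$ by
\[g_\sigma(\theta,\zeta,\eta,x)=\Re(e^{i\theta}\zeta^3)+\Re(e^{i\sigma\theta}\eta^2)+x_1x_2+x_3^2+\dots+x_{n-5}^2.\]
Its critical set is the circle $c=S^1\times\{0\}$. Let $E$ be the Euler field with weight $\frac13$ on $\zeta$ and weight $\frac12$ on $\eta$ and $x$. It vanishes on $c$ and satisfies $Eg_\sigma=g_\sigma$.

\begin{lem}\label{l:local}
Let $X$ be a compact cobordism with lower end $X_-$, possibly with a product vertical boundary. Suppose that it carries a height function whose critical set is a single circle, near which it is $g_\sigma$. Then $X$ is built on $X_-$ with one $3$-handle and one $4$-handle. The homology $H_*(X,X_-;\Z)$ is $\Z/3$, in degree $3$, if $\sigma=0$, and it vanishes if $\sigma=1$.
\end{lem}

\begin{proof}
For small $\delta>0$, the function $\Re(e^{i\theta}\zeta^3)-3\delta\Re\zeta$ on $S^1\times\C$ has two critical points, at $\theta=0$ and $\zeta=\pm\sqrt\delta$. They are non-degenerate, of indices $1$ and $2$. The quadratic terms of $g_\sigma$ add $2$ to the index. This gives the handles.

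The homology is that of the pair $(\{g_\sigma\leq0\},\{g_\sigma\leq0\}\setminus c)$, which fibers over $S^1$. The fiber is a cone. Its link is homotopy equivalent to the join of three points (from $\zeta$), a $0$-sphere (from $\eta$) and a $0$-sphere (from $x$). So the fiber pair has homology $\Z^2$, in degree $3$.

The monodromy is $(\zeta,\eta)\mapsto(e^{\pm2\pi i/3}\zeta,(-1)^\sigma\eta)$. It acts on $\Z^2$ by $(-1)^\sigma\rho$, where $\rho^2+\rho+1=0$. Since $\det(1-\rho)=3$ and $\det(1+\rho)=1$, the Wang sequence gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{t:nonspin}}

\subsubsection*{Step 1: The manifolds}
Let $F$ be the non-trivial linear $S^{n-3}$-bundle over $S^2$. It is simply connected and contains a $2$-sphere on which $w_2\neq0$. Its stable tangent bundle is pulled back from $S^2$, so $TF\otimes\C$ is stably trivial.

Put $U=S^1\times D^{n-1}$ and $X=U\cap\{|g_0|\leq\eps\}$. As $E$ is transverse to $\del U$, zero is a regular value of $g_0|_{\del U}$. So for small $\eps$, $X$ is a cobordism with product vertical boundary. The flow of $E$ identifies its lower end $X_-$ with $\del U\cap\{g_0\leq-\eps\}$. This set misses the circle $\{x_3=1\}$, so it lies in a copy of $S^1\times\R^{n-2}$ in $\del U$. Embed that copy in a ball in $F$, and define
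\[C=X\cup\bigl((F\setminus\operatorname{int}X_-)\times[-\eps,\eps]\bigr).\]
Then $g_0/\eps$ extends to a function $f\colon C\to[-1,1]$ with critical set $c$. Write $\del_\pm C=f^{-1}(\pm1)$, so that $\del_-C=F$.

By Lemma \ref{l:local}, $C$ is simply connected, both $\del_\pm C$ are connected, and $H_*(C,\del_-C)$ is $\Z/3$ in degree $3$. By duality, $H_*(C,\del_+C)$ is $\Z/3$ in degree $n-4\neq3$. A stable trivialization of $TF\otimes\C$ extends over $C$, because $S^1\times\R^{n-2}\to U$ is a homotopy equivalence. Set
\[L=C\cup_{\del_-C}C,\qquad L'=C\cup_{\del_+C}C.\]
Both are simply connected and non-spin, and both retract onto $C$. Thus $H_3(L)\cong H_3(C)\oplus\Z/3$ and $H_3(L')\cong H_3(C)$.

\subsubsection*{Step 2: One family containing both doubles}
Extend $C$ and $f$ over collars. The extended manifold has a Legendrian embedding in $\R^{2n+1}$, by the h-principle and general position. After rescaling the fibers, we may regard any compact part of its $1$-jet space as a subset of $\R^{2n+1}$. For small $\delta\in\R$ put
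\[\Lambda_\delta=\{(q,w_1,w_2):\ w_1^2=1+f(q)+\delta,\ \ w_2^2=1-f(q)-\delta\}.\]
This closed manifold is made of four copies of $C$. For $t\in[0,1]$ define a Legendrian map from $\Lambda_\delta$ to the $1$-jet space by
\[\iota_{\delta,t}(q,w_1,w_2)=\bigl(q,\ (w_1-tw_2)\,df,\ \tfrac23(w_1^3+tw_2^3)\bigr).\]
It is an immersion for $t>0$. Changing the sign of just one non-zero $w_i$ changes the last coordinate. So at a double point both signs change, $w_1^3=-tw_2^3\neq0$, and $df=0$. This forces $q\in c$ and $(1+\delta)^3=t^2(1-\delta)^3$.

In particular, $\iota_{\delta,1}$ is an embedding for $\delta\neq0$. For $\delta>0$ all the maps $\iota_{\delta,t}$ with $t>0$ are embeddings. The map $\iota_{\delta,0}$ folds $\Lambda_\delta$ onto an embedded copy of
\[L=\{(q,w_1):\ w_1^2=1+f+\delta,\ \ f+\delta\leq1\},\]
on which $w_2^2$ is a defining function. Since $\del_tz=\frac23w_2^3$, this family is a collapse. By the symmetry $(w_1,w_2,f,\delta)\mapsto(w_2,w_1,-f,-\delta)$, the Legendrian $\iota_{\delta,1}$ collapses onto $L'$ for $\delta<0$.

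For $n\geq3$, every trivialization of the complexified tangent bundle of a connected $n$-manifold with non-empty boundary is induced by an embedding as an exact filling \cite[Section 4]{EGL}. Realize $L$ and $L'$ in this way, with the trivializations induced by the two collapses. By Corollary \ref{c:recog}, it remains to show that $\iota_{\delta,1}$ and $\iota_{-\delta,1}$ are Legendrian isotopic in $\R^{2n+1}$.

\subsubsection*{Step 3: Resolutions, and a change of front projection}
The immersion $\iota=\iota_{0,1}$ of $\Lambda=\Lambda_0$ has one circle of double points. Its preimage consists of a circle $c_0$ in the copy $\{w_1<0<w_2\}$ of $C$ and a circle $c_1$ in the copy $\{w_2<0<w_1\}$. The corresponding sheets are the graphs of
\[\mp\tfrac23\bigl((1+f)^{3/2}-(1-f)^{3/2}\bigr).\]
The second function minus the first is $f$ times a positive function. After a change of coordinates $z\mapsto a(q)z+b(q)$ with $a>0$, we thus have a contact chart near the double circle in which the sheets are the zero section and $j^1g_0$.

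Consider any smooth family $\iota_\delta$ of Legendrian immersions with $\iota_0=\iota$. Suppose that $\alpha(\del_\delta\iota_\delta)|_{\delta=0}$ is larger at each point of $c_1$ than at the matching point of $c_0$. This condition does not involve the chart. In the chart, the sheets of $\iota_\delta$ differ by $g_0+\delta\kappa$, where $\kappa$ depends smoothly on $\delta$ and is positive near $c$. On the zero set of this difference,
\[E(g_0+\delta\kappa)=\delta(E\kappa-\kappa),\]
which is non-zero near $c$ for small $\delta\neq0$. So $\iota_\delta$ is an embedding for small $\delta\neq0$. We call it a positive or negative \emph{resolution}, according to the sign of $\delta$.

Any two such families are joined by linear interpolation in an immersed $1$-jet neighborhood of $\iota$, and the estimate is uniform along the interpolation. Each resolution is therefore unique up to Legendrian isotopy. The family $\iota_{\delta,1}$ is of this kind. So we may use any chart and any such family to compare the two resolutions.

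Let $R_\theta$ be the Hessian of $\Re(e^{i\theta}\eta^2)$ in $\eta\in\R^2$, and put $A_\theta=R_\theta^{-1}-R_0^{-1}$. The transformation
\[\eta\mapsto\eta+A_\theta p_\eta,\qquad p_\theta\mapsto p_\theta-\tfrac12\langle A'_\theta p_\eta,p_\eta\rangle,\qquad z\mapsto z+\tfrac12\langle A_\theta p_\eta,p_\eta\rangle,\]
with the other coordinates unchanged, is a strict contactomorphism. It fixes the zero section and takes $j^1g_0$ to $j^1g_1$.

Next put $v=|v|e^{i\theta}$, $x_1=1-|v|^2$ and $x_2=u$, and rescale $\zeta$ and $\eta$ by powers of $|v|$. This identifies $g_1$ near $c$ with the function
\[G=(1-|v|^2)u+\Re(v\zeta^3)+\Re(v\eta^2)+x_3^2+\dots+x_{n-5}^2\]
on $\R^n$ near the unit circle of the $v$-plane. We call this circle $c$ too. It is the whole critical set of $G$. We now have a chart near the double circle in which the sheets are the zero section and $j^1G$.

\subsubsection*{Step 4: Extending the chart}
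Let $D$ be the unit disk of the $v$-plane. Along $D$ we have $G=0$ and $dG=(1-|v|^2)\,du$. Hence
\[\Delta=\{(q,\,s\,dG(q),\,0):\ q\in D,\ 0\leq s\leq1\}\subset J^1\R^n\]
is an isotropic $3$-ball. It is bounded by two disks, $D_0$ in the zero section and $D_1$ in $j^1G$, which meet along $c$. We claim that the germ of the chart extends to a contact embedding $\Phi\colon O\to\R^{2n+1}$ of a neighborhood $O$ of $\Delta$, such that $\Phi^{-1}(\iota(\Lambda))$ consists of the two model sheets only.

The chart identifies a neighborhood of $\del D_i$ in its sheet with a neighborhood of $c_i$ in $\Lambda$. As $C$ is simply connected, this identification extends to an embedding of $D_i$ in the copy of $C$ that contains $c_i$. The obstruction to extending the normal framing of $D_i$ lies in $\pi_1SO(n-2)=\Z/2$. Taking a connected sum with a $2$-sphere on which $w_2\neq0$ changes the obstruction, so we may assume that it vanishes for both disks. \emph{This is the only place where we use that $C$ is not spin.}

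We thus embed neighborhoods of $D_0$ and $D_1$ in their sheets into $\Lambda$. The Legendrian neighborhood theorem extends the chart to a contact embedding of a neighborhood of $\del\Delta$ that takes the sheets into $\iota(\Lambda)$. Its differential along $\del\Delta$ defines an element of $\pi_2U(n)=0$. By the relative h-principle for subcritical isotropic embeddings, it extends isotropically over $\Delta$, together with the trivialization of the symplectic normal bundle. Since $3+n<2n+1$, we may assume that $\Delta$ is embedded with interior disjoint from $\iota(\Lambda)$. The isotropic neighborhood theorem now gives $\Phi$, and we shrink $O$ to obtain the claim.

\subsubsection*{Step 5: Isotoping one resolution to the other}
Put
\[\varrho=\bigl(u^2+|\zeta|^6+|\eta|^4+|x|^4\bigr)^{1/2},\qquad x=(x_3,\dots,x_{n-5}).\]
Let $E'$ be the Euler field with weights $1,\frac13,\frac12,\frac12$ on $u,\zeta,\eta,x$. Then $E'G=G$ and $E'\varrho=\varrho$. Both $G/\varrho$ and $d\varrho$ are bounded near $D$.

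Choose a cutoff $b(v)$ that equals $1$ near $D$ and is supported in a slightly larger disk. Then choose a logarithmic cutoff $\chi(\varrho)$, equal to $1$ near $0$, for which both the support and $\sup|\varrho\chi'|$ are small. For $0\leq\mu<1$ put $a_\mu=1-\mu b\chi>0$. The form $G\,da_\mu$ is uniformly small. So over $S=\operatorname{supp}(b\chi)$ the graph $j^1(a_\mu G)$ is close to $\Delta$, and lies in a fixed compact subset of $O$. The same is true of the zero section over $S$.

Call a function on $\R^n$ \emph{admissible} if it equals $G$ outside $S$, its $1$-jet over $S$ lies in $O$, and $0$ is a regular value. Substituting its graph for the sheet $j^1G$ turns $\iota(\Lambda)$ into an embedded Legendrian. A path of admissible functions gives a Legendrian isotopy.

Take a small ball $U=\{|v|\leq1+r,\ \varrho\leq r\}$ near which $b\chi=1$. Let $\kappa\geq0$ equal $1$ on $U$ and be supported where $b\chi=1$. Choose $\delta>0$ so small that $G+s\kappa$ has no critical points off $c$ for $|s|\leq\delta$. Then $G\pm\delta\kappa$ represent the two resolutions.

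The hypersurface $\{G=0\}$ is transverse to the faces and the corner of $U$. Indeed, $\del_uG\neq0$ on the face $\{|v|=1+r\}$, while $E'$ is tangent to this face and to $\{G=0\}$, and is transverse to $\{\varrho=r\}$. So for small $\delta$ the set $X=U\cap\{|G|\leq\delta\}$ is a cobordism with product vertical boundary. The backward flow of $E'$ retracts $U$ onto $X$, so $X$ is contractible. By Lemma \ref{l:local} with $\sigma=1$, its handles have index and coindex at least $3$, and $H_*(X,X_-)=0$. Hence $X$ is a simply connected h-cobordism.

The h-cobordism theorem \cite{Mi} gives a function $G'$ without critical points that equals $G$ outside a compact subset of $\operatorname{int}X$ and satisfies $|G'|<\delta$ on $\operatorname{int}X$. Consider the piecewise linear path
\[G+\delta\kappa\ \rightsquigarrow\ G'+\delta\kappa\ \rightsquigarrow\ G'-\delta\kappa\ \rightsquigarrow\ G-\delta\kappa.\]
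On the first and last segments the function does not change near its zero set. On the middle segment it has no critical points. So $0$ is a regular value throughout.

This path is supported where $a_\mu=1-\mu$. After multiplication by $a_\mu$ with $\mu$ close to $1$, it is therefore a path of admissible functions. Finally, for small $\delta$ the functions $a_\mu(G\pm\delta\kappa)$ are admissible for all $\mu\in[0,1)$. They join the ends of the new path to $G\pm\delta\kappa$. The two resolutions are thus Legendrian isotopic.\qed

\subsection{Proof of Corollary \ref{c:BC}}

Take $L$ and $L'$ as in Theorem \ref{t:nonspin}. As in Section \ref{s:conv}, the double $\Lambda(L,L)$ has an exact filling $W$ diffeomorphic to $N'$. Since $H_3(L)\not\cong H_3(L')$, we have $H_*(W,L_-;\Z)\neq0$. Close $W$ up as in Step 3 of Section \ref{s:fill}. By excision, $H_*(W^+,Q;\Z)\neq0$. A suspension deformation retracts onto each of its ends, so $W^+$ is not isotopic to one.\qed

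\begin{thebibliography}{99}

\bibitem{BS} J.-F.~Barraud and L.~S.~Su\'arez, \emph{The fundamental group of a rigid Lagrangian cobordism}, arXiv:1702.02345.

\bibitem{BGZ} K.~Barth, H.~Geiges and K.~Zehmisch, \emph{The diffeomorphism type of symplectic fillings}, J. Symplectic Geom. 17 (2019).

\bibitem{BC} P.~Biran and O.~Cornea, \emph{Lagrangian cobordism. I}, J. Amer. Math. Soc. 26 (2013).

\bibitem{CiE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc., 2012.

\bibitem{Co} M.~M.~Cohen, \emph{A course in simple-homotopy theory}, Springer, 1973.

\bibitem{CE} S.~Courte and T.~Ekholm, \emph{Lagrangian fillings and complicated Legendrian unknots}, arXiv:1712.07849.

\bibitem{E} T.~Ekholm, \emph{Non-loose Legendrian spheres with trivial contact homology DGA}, J. Topol. 9 (2016).

\bibitem{EGL} Y.~Eliashberg, S.~Ganatra and O.~Lazarev, \emph{Flexible Lagrangians}, Int. Math. Res. Not. (2020), arXiv:1510.01287.

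\bibitem{HR} J.~Hughes and A.~Roy, \emph{Legendrian doubles, twist spuns, and clusters}, arXiv:2505.17901.

\bibitem{LC} P.~Lambert-Cole, \emph{Legendrian products}, arXiv:1301.3700.

\bibitem{La} O.~Lazarev, \emph{Contact manifolds with flexible fillings}, arXiv:1610.04837.

\bibitem{LS} O.~Lazarev and Z.~Sylvan, \emph{Prime-localized Weinstein subdomains}, Geom. Topol. 27 (2023).

\bibitem{Lz} L.~Lazzarini, \emph{Relative frames on $J$-holomorphic curves}, J. Fixed Point Theory Appl. 9 (2011).

\bibitem{McD} D.~McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. 103 (1991).

\bibitem{Mi} J.~Milnor, \emph{Lectures on the h-cobordism theorem}, Princeton Univ. Press, 1965.

\bibitem{MS} E.~Murphy and K.~Siegel, \emph{Subflexible symplectic manifolds}, Geom. Topol. 22 (2018).

\bibitem{Su} L.~S.~Su\'arez, \emph{Exact Lagrangian cobordism and pseudo-isotopy}, Internat. J. Math. 28 (2017), arXiv:1412.0697.

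\bibitem{Y} Y.~Yildirim, \emph{Classification of Legendrian doubles and suspensions}, arXiv:2609.08557.

\end{thebibliography}
\end{document}
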